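\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
{\theoremstyle{definition} \newtheorem{defin}[theorem]{Definition}}
{\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}}

\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Zbb}{{\mathbb{Z}}}
\DeclareMathOperator{\ord}{ord}

\title[Hodge numbers and K-inequalities]{Towers of blow-ups, and the
behavior of Hodge numbers under K-inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the linear inequalities between the Hodge numbers of two
birational nonsingular projective varieties which follow from an inequality
$K_X\le K_Y$ between their canonical divisors. In dimension at least four,
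the variety with the smaller canonical divisor may have much larger
cohomology, and this happens in every birational class. In particular, the
embedding of derived categories conjectured by Kawamata is ruled out
already by Hochschild homology, even for maps which are isomorphisms in
codimension one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents


\section{Introduction}\label{intro}
In \cite{Bat2}, Victor Batyrev proved that birational Calabi-Yau manifolds
have the same Betti numbers. The natural setting for this result was
isolated by Chin-Lung Wang \cite{Wang}. Given birational nonsingular
projective varieties $X$ and $Y$, write
$$X\le_K Y$$
if the pull-back of $K_Y$ to a common resolution exceeds the pull-back of
$K_X$ by an effective divisor. This is the case, for instance, if $Y$ is a
blow-up of $X$, or if $X$ is obtained from $Y$ by steps of the minimal
model program. When the two pull-backs are equal, $X$ and $Y$ are
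{\em K-equivalent.\/} They then have the same Betti numbers (\cite{Wang}),
and the same Hodge numbers, by Kontsevich's motivic integration
(\cite{Bat1}, \cite{DL}); see \cite{SS} for recent work on integral
cohomology.

It has long been expected that an {\em inequality\/} of canonical divisors
should likewise force an inequality in cohomology. Wang raised the question
in \cite{Wang}, with minimal models as the main case of interest. Yujiro
Kawamata's {\em DK hypothesis\/} (\cite{Kaw1}, \cite{Kaw3}) gives the
expectation a categorical form: if $X\le_K Y$, there should be a fully
faithful functor $D^b(X)\to D^b(Y)$ between the bounded derived categories
of coherent sheaves. Such a functor is known to exist for blow-ups along
nonsingular centers (\cite{Orl1}), for standard flips (\cite{BO}), and for
toroidal flips and divisorial contractions (\cite{Kaw2}). Its existence
implies that
$$\sum_{p-q=i}h^{p,q}(X)\le \sum_{p-q=i}h^{p,q}(Y)$$
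for all $i$, since these sums are the dimensions of the Hochschild homology
groups.

The purpose of this paper is to decide which inequalities of this kind
actually hold. Few of them do. We prove (Theorem~\ref{mainthm}) that, up
to the symmetries of the Hodge diamond, a linear combination of Hodge
numbers is nondecreasing with respect to $\le_K$ {\em if and only if\/} it
has the form
$$\sum_p \lambda_{p,0}\, h^{p,0}+\sum_p \lambda_{p,1}\, h^{p,1}\quad,
\qquad\text{with all $\lambda_{p,1}\ge 0$.}$$
Thus all Hodge numbers are monotone in dimension at most three, while
neither $b_4$ nor $\sum_p h^{p,p}$ is monotone in any higher dimension.
The failure is not marginal: in every birational class of dimension at
least four there are pairs $X\le_K Y$ for which the total Betti number of
$X$ exceeds that of $Y$ by any prescribed factor (Theorem~\ref{ratiothm}).
In particular, the DK hypothesis is false for K-inequalities
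(Corollary~\ref{DKcor}). One explicit pair is obtained by blowing up
$\Pbb^4$ four times to get $X$, and six times to get $Y$
(Example~\ref{P4}).

One could hope to rescue the expectation by requiring $X$ and $Y$ to be
isomorphic in codimension one. To treat this and all similar restrictions
at once, we attach to a K-inequality a {\em depth:\/} the smallest log
discrepancy at which the inequality is strict. Isomorphisms in codimension
one are the inequalities of depth at least two. Theorem~\ref{mainthm} gives
the complete answer for every depth. Increasing the depth by one moves the
region of the Hodge diamond where monotonicity fails inward by one step,
and has no other effect.

The construction is local in nature. We start from a divisor with simple
normal crossings, and repeatedly blow up the intersection of two of its
components. The discrepancies of the resulting variety are given by a
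piecewise linear function, which depends only on the {\em pattern\/} of the
blow-ups. Its Hodge numbers, on the other hand, are a sum of contributions
from the strata of the original divisor. We exhibit two patterns, involving
four components, for which the piecewise linear functions are ordered in
one way (Proposition~\ref{ineq}) and the contributions of the deepest
stratum are ordered in the opposite way (Proposition~\ref{hodge}). It only
remains to choose the divisor so that this stratum dominates. A
`suspension' (Lemma~\ref{susp}) then carries the example to every depth.

The positive half of Theorem~\ref{mainthm} is obtained by reading off the
leading term in the change-of-variables formula of Kontsevich, Batyrev and
Denef-Loeser, and involves no new idea. The new content is the converse,
which shows that this leading term is all there is. The form of the
statement is modeled on the theorem of Kotschick and Schreieder \cite{KS},
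that the $h^{p,0}$ span the birationally invariant combinations of Hodge
numbers. In toric language, the contribution of a stratum is a local
$h$-polynomial in the sense of Stanley \cite{Sta}; we will not need this
interpretation.

Our examples have $X$ far from minimal, and are never K-equivalences. They
have no bearing on the case in which $K_X$ is nef, nor on the part of the
DK hypothesis that concerns equivalences.


\section{K-inequalities and their depth}\label{depthsec}

\subsection{}\label{conv}
We work over $\Cbb$. For a nonsingular projective scheme $X$, possibly
disconnected or empty, we let
$$H(X):=\sum_{p,q}h^{p,q}(X)\,u^pv^q\quad,$$
and we set $w=uv$. Recall that $H$ is multiplicative on products; that the
projectivization of a rank~$2$ vector bundle over $X$ has polynomial
$(1+w)H(X)$; and that the blow-up of $X$ along a nonsingular center $Z$ of
codimension~$2$ has polynomial
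$$H(X)+w\,H(Z)\quad.$$

\subsection{}
Let $X$, $Y$ be nonsingular projective varieties of dimension $n$, whose
function fields are identified by a birational map. A {\em divisor over
$X$\/} is a prime divisor $E$ on a nonsingular projective variety $Z$ with
a birational morphism to~$X$. We identify divisors defining the same
valuation $\ord_E$, so that divisors over $X$ and over $Y$ are the same
thing. The {\em log discrepancy\/} of $E$ is the positive integer
$$a_X(E):=1+\ord_E K_{Z/X}\quad.$$
It equals $1$ precisely when $E$ is a divisor on $X$ itself. If $D$ is a
reduced divisor with simple normal crossings on $X$, then
\begin{equation}\label{lc}
a_X(E)\ge \ord_E D\quad;
\end{equation}
that is, $(X,D)$ is log canonical (\cite{KM}, \S2.3).

With this notation, $X\le_K Y$ means that $a_Y(E)\le a_X(E)$ for all~$E$.

\begin{defin}\label{depthdef}
The {\em depth\/} of a K-inequality $X\le_K Y$ is the minimum of $a_Y(E)$
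over all divisors $E$ such that $a_Y(E)<a_X(E)$. If there are none, the
depth is infinite.
\end{defin}

Every K-inequality has depth at least $1$, and those of infinite depth are
the K-equivalences. If $X\le_K Y$, every divisor on $X$ is a divisor on
$Y$. The depth is at least $2$ exactly when the converse also holds, that
is, when $X$ and $Y$ are isomorphic in codimension one.

\subsection{}
Let $e(\cdot)$ be the Hodge-Deligne polynomial. It is additive over
decompositions into locally closed subsets, its degree in $v$ is at most
the dimension, and $e(X)(u,v)=H(X)(-u,-v)$ for $X$ nonsingular and
projective.

We will use the following form of the change-of-variables formula
(\cite{Bat1}, \cite{DL}). Let $Z\to X$ be a birational morphism of
nonsingular projective varieties, whose exceptional locus is contained in a
simple normal crossing divisor with components $E_i$. Let $E_I^\circ$ be
the set of points of $Z$ lying on $E_i$ precisely for $i\in I$. Then
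\begin{equation}\label{cov}
e(X)=\sum_I e(E_I^\circ)\prod_{i\in I}\frac{w-1}{w^{a_X(E_i)}-1}\quad.
\end{equation}

\begin{prop}\label{positive}
Assume $X\le_K Y$, with depth at least $k$. Then for all~$p$:
\begin{itemize}
\item $h^{p,q}(X)=h^{p,q}(Y)$ if $q<k$;
\item $h^{p,k}(X)\le h^{p,k}(Y)$.
\end{itemize}
In particular, $H(X)=H(Y)$ if $X$ and $Y$ are K-equivalent.
\end{prop}

\begin{proof}
Choose $Z$ and the $E_i$ so that \eqref{cov} applies to both $X$ and $Y$,
and let $\alpha_i=a_X(E_i)$, $\beta_i=a_Y(E_i)$. Subtract the two formulas,
and expand in decreasing powers of $v$.

The terms for which $\alpha_i=\beta_i$ for all $i\in I$ cancel. For any
other $I$ we have
$$k\le \sum_{i\in I}\beta_i<\sum_{i\in I}\alpha_i\quad.$$
Now $e(E_I^\circ)$ has degree at most $n-|I|$ in $v$, and the expansion of
$(w-1)/(w^a-1)$ begins with $w^{1-a}$. So the term for $X$ has degree less
than $n-k$. The same is true of the term for $Y$, unless $I=\{i\}$ with $i$
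in the set
$$J=\{i \,:\, \beta_i=k<\alpha_i\}\quad.$$
Also, $e(E_i)-e(E_i^\circ)$ has degree at most $n-2$. Hence
$$e(Y)-e(X)= w^{1-k}\sum_{i\in J}e(E_i)+
\text{(terms of degree $<n-k$ in $v$)}\quad.$$
Compare the coefficients of $u^{n-p}v^{n-q}$, and use Serre duality on $X$,
$Y$, and $E_i$. For $q<k$ this gives the first statement. For $q=k$ it
gives
$$h^{p,k}(Y)-h^{p,k}(X)=\sum_{i\in J}h^{p-k,0}(E_i)\ge 0\quad,$$
as needed.
\end{proof}


\section{Towers of blow-ups}\label{towers}

\subsection{}
A {\em marking\/} of a nonsingular projective variety $V$ is a finite
family of nonsingular divisors, without common components, whose union has
simple normal crossings. A marked divisor is allowed to be disconnected, or
empty. Each marked divisor is declared to be either {\em horizontal\/} or
{\em vertical.\/} A {\em stratum\/} is an intersection of marked divisors.

A {\em step\/} is the blow-up of the intersection $D\cap A$ of a vertical
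divisor $D$ and a horizontal divisor $A$. We mark the blow-up by the proper
transforms of the marked divisors, which keep their names and their types,
and by the exceptional divisor, which is declared vertical. We allow
$D\cap A=\emptyset$; in this case the step only adds an empty divisor to
the marking.

\begin{defin}
A {\em tower\/} over $V$ is a finite sequence of steps starting from~$V$.
We denote a tower and the variety it produces by the same letter.
\end{defin}

The vertical divisors of $V$ are said to have {\em level\/}~$0$. If $D$
has level $\ell$, the exceptional divisor over $D\cap A$ has
level~$\ell+1$.

\subsection{}
The next lemma, together with \S\ref{conv}, computes the Hodge numbers of
any tower.

\begin{lemma}\label{strata}
Consider the step with center $D\cap A$ and exceptional divisor~$D'$. Let
$W$ be the intersection of a set $I$ of marked divisors, and let $W'$ be
the intersection of their proper transforms.
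\begin{itemize}
\item If $I$ contains neither $D$ nor $A$, then $W'$ is the blow-up of $W$
along $W\cap D\cap A$, and $W'\cap D'$ is a $\Pbb^1$-bundle over
$W\cap D\cap A$.
\item If $I$ contains exactly one of $D$, $A$, then $W'\cong W$ and
$W'\cap D'\cong W\cap D\cap A$.
\item If $I$ contains both, then $W'=\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
In suitable local analytic coordinates the marked divisors are coordinate
hyperplanes, and the step is the product of a polydisk with the blow-up of
a plane at the origin. The statements are clear in this model.
\end{proof}

\subsection{}\label{orders}
Next, we compute discrepancies. A divisor $E$ over $V$ assigns to each
marked divisor $D$, at each stage of a tower, an {\em order\/}
$\ord_E D\in\Zbb_{\ge 0}$. The ideal of $D\cap A$ is the sum of the ideals
of $D$ and $A$. Therefore a step acts on orders by the following rule:
\begin{quote}
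if $D$, $A$ have orders $t$, $x$, and $\mu=\min(t,x)$, then after the step
$D$, $A$, $D'$ have orders $t-\mu$, $x-\mu$, $\mu$, and all other orders
are unchanged.
\end{quote}
We say that the step {\em consumes\/} $\mu$.

This rule may be applied to an arbitrary assignment of nonnegative integers
to the marked divisors of $V$, whether or not it comes from a valuation.
For a tower $X$ we obtain two functions of these initial orders:
\begin{itemize}
\item $\kappa_X$: the total amount consumed by all the steps;
\item $\sigma_X$: the sum of the final orders of all the marked divisors.
\end{itemize}
The following facts are immediate from the rule:
\begin{itemize}
\item the order of a given marked divisor never increases;
\item the sum of the horizontal orders decreases by $\kappa_X$;
\item the sum of the vertical orders does not change;
\item $\kappa_X=\sum_D \ell(D)\, t(D)$, where $D$ ranges over the vertical
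divisors of $X$, with level $\ell(D)$ and final order $t(D)$.
\end{itemize}

\begin{defin}\label{kord}
A pair $(X,Y)$ of towers over the same marked variety is
{\em $k$-ordered\/} if, for all initial orders, we have
$\kappa_X\le\kappa_Y$, and further $\sigma_Y\ge k$ whenever
$\kappa_X<\kappa_Y$.
\end{defin}

For $k=1$ the second requirement is automatic: if $\kappa_Y>0$, then some
final vertical order is positive.

\begin{lemma}\label{kordlem}
If $(X,Y)$ is $k$-ordered, then $X\le_K Y$, with depth at least~$k$. If
$\kappa_X=\kappa_Y$, then $X$ and $Y$ are K-equivalent.
\end{lemma}

\begin{proof}
Take the initial orders defined by a divisor $E$ over $V$. The centers have
codimension~$2$, so the relative canonical divisor of a step is its
exceptional divisor. The order of this divisor is the amount consumed.
Hence
$$a_X(E)=a_V(E)-\kappa_X\quad,\qquad a_Y(E)=a_V(E)-\kappa_Y\quad.$$
The statements follow, since $a_Y(E)\ge\sigma_Y$ by \eqref{lc}.
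\end{proof}

\subsection{}
Let $D$ be vertical and $A$ horizontal. The {\em chain of length $j$ from
$D$ along $A$\/} is the sequence of steps with centers $D_0\cap A,\dots,
D_{j-1}\cap A$, where $D_0=D$ and $D_{i+1}$ is the exceptional divisor over
$D_i\cap A$.

\begin{lemma}\label{chain}
With this notation:
\begin{itemize}
\item All $j$ centers are isomorphic to the first one.
\item If $D$, $A$ start with orders $t$, $x$, then the chain consumes
$\min(x,jt)$. The final orders $t_i$ of the $D_i$ satisfy
$\sum_i t_i=t$ and $\sum_i i\,t_i=\min(x,jt)$.
\end{itemize}
\end{lemma}

\begin{proof}
The first statement is the second case of Lemma~\ref{strata}. For the
second statement we may assume $j\ge 1$. If $x<t$, the first step consumes
$x$ and the others consume nothing. If $x\ge t$, the first step leaves
$D_1$, $A$ with orders $t$, $x-t$; by induction on $j$ the chain consumes
$$t+\min(x-t,(j-1)t)=\min(x,jt)\quad.$$
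The relations among the $t_i$ hold because each step transfers the amount
it consumes from some $D_i$ to $D_{i+1}$.
\end{proof}

It follows that several chains along the same $A$, of lengths $j_\nu$ and
starting from distinct divisors of orders $t_\nu$, consume together
$\min(x,\sum_\nu j_\nu t_\nu)$.


\section{The basic example}\label{basic}

\subsection{}\label{XY}
Let $V$ be marked by two horizontal divisors $A$, $B$ and two vertical
divisors $R$, $S$. Fix an integer $m\ge 2$.

The tower $X$ is defined as follows:
\begin{itemize}
\item[(X1)] blow up $S\cap B$;
\item[(X2)] blow up $S\cap A$;
\item[(X3)] perform the chain of length $m$ from $R$ along $A$.
\end{itemize}

The tower $Y$ is defined as follows:
\begin{itemize}
\item[(Y1)] blow up $S\cap A$, with exceptional divisor $S_1$;
\item[(Y2)] blow up $R\cap A$, with exceptional divisor $R_1$;
\item[(Y3)] perform the chain of length $m-1$ from $R_1$ along $B$, with
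exceptional divisors $R_2,\dots,R_m$;
\item[(Y4)] for $j=1,\dots,m-1$, perform the chain of length $m-j$ from
$R_j$ along~$A$;
\item[(Y5)] blow up $S_1\cap B$;
\item[(Y6)] blow up $S\cap B$.
\end{itemize}

\begin{prop}\label{ineq}
The pair $(X,Y)$ is $1$-ordered. In particular, $X\le_K Y$.
\end{prop}

\begin{proof}
Let $a$, $b$, $r$, $s$ be the initial orders of $A$, $B$, $R$, $S$. Step
(X1) consumes $\min(s,b)$. Then (X2) and (X3) together consume
$\min(a,\,s-\min(s,b)+mr)$. Therefore
$$\kappa_X=\min(a+b,\;a+s,\;s+mr)\quad.$$
We have to show that $\kappa_Y$ is at least this large.

First assume $a\le r+s$. Then (Y1) and (Y2) together consume $a$. After
(Y1) the orders of $S$ and $S_1$ add up to $s$, and they do not change
until (Y5). So either (Y5) and (Y6) together consume $s$, or $B$ ends with
order~$0$. In both cases the order of $B$ decreases by at least $\min(b,s)$
along the tower. Hence
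$$\kappa_Y\ge a+\min(b,s)\ge\kappa_X\quad.$$

Now assume $a>r+s$. Then (Y1) and (Y2) together consume $r+s$, leaving
$R_1$ with order $r$ and $A$ with order $a-r-s$. By Lemma~\ref{chain}, (Y3)
consumes $\beta=\min(b,(m-1)r)$, and leaves the $R_j$ with orders $t_j$
such that
$$\sum_{j=1}^m t_j=r\quad,\qquad \sum_{j=1}^m (j-1)\,t_j=\beta\quad.$$
Thus $\sum_j(m-j)t_j=(m-1)r-\beta$, and (Y4) consumes
$\min(a-r-s,\,(m-1)r-\beta)$. Adding up,
$$\kappa_Y\ge\min(a+\beta,\;s+mr)\quad.$$
If $\beta=b$, this is at least $\kappa_X$. Otherwise $\beta=(m-1)r$, so
$a+\beta>s+mr$, and again $\kappa_Y\ge s+mr\ge\kappa_X$.
\end{proof}

\subsection{}
We denote the strata {\em of $V$\/} by juxtaposition, so that $RAB$ stands
for $R\cap A\cap B\subset V$. The deepest one is
$$C:=R\cap S\cap A\cap B\quad.$$

\begin{prop}\label{hodge}
Let $P=H(V)+w\big(H(SA)+H(SB)+m\,H(RA)\big)$. Then
\begin{align*}
H(X)&=P+m\,w^2H(C)\quad,\\
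H(Y)&=P+w^2H(C)+w(1+w)\left(\binom m2 H(RAB)+H(SAB)\right)\quad.
\end{align*}
\end{prop}

\begin{proof}
By \S\ref{conv} it suffices to identify the centers. We do this by means of
Lemma~\ref{strata}. Note that a stratum is unchanged by a step whose center
is disjoint from it, and also by a step involving exactly one of the
divisors which define it.

The centers of (X1) and (X2) are isomorphic to $SB$ and $SA$. The stratum
$R\cap A$ is blown up along $C$ by (X1), and is unchanged by (X2). Hence
each of the $m$ centers of (X3) has polynomial $H(RA)+wH(C)$. This proves
the first formula.

For $Y$, the centers are as follows.
\begin{itemize}
\item The centers of (Y1) and (Y2) are isomorphic to $SA$ and $RA$.

\item The stratum $R\cap A\cap B$ is unchanged by (Y1). So after (Y2) the
stratum $R_1\cap B$ is a $\Pbb^1$-bundle over $RAB$, and hence so are the
$m-1$ centers of (Y3).

\item When $R_j$ is created, $R_j\cap A\cap B$ is isomorphic to $RAB$, by
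induction on $j$. At that moment $R_j\cap A$ is isomorphic to $RA$ if
$j=1$, and is a $\Pbb^1$-bundle over $RAB$ if $j\ge 2$. For $j\le m-1$ this
stratum does not change until it is used as a center in (Y4). Indeed, the
step with center $R_j\cap B$ involves $R_j$, and separates it from $B$; the
later centers of (Y3) are then disjoint from $R_j$; and the earlier steps
of (Y4) involve~$A$. Thus (Y4) has $m-1$ centers isomorphic to $RA$, and
$\binom{m-1}2$ centers which are $\Pbb^1$-bundles over $RAB$.

\item After (Y1), the stratum $S_1\cap B$ is a $\Pbb^1$-bundle over $SAB$.
Step (Y2) blows it up along $S_1\cap B\cap R\cap A\cong C$. The steps of
(Y3) involve $B$. The centers of (Y4) lie over $R_1,\dots,R_{m-1}$, which
by then are disjoint from $B$. Hence the center of (Y5) has polynomial
$(1+w)H(SAB)+wH(C)$.

\item The center of (Y6) is isomorphic to $SB$. Indeed, (Y1) involves $S$
and separates it from $A$; the centers of (Y2) and (Y4) are then disjoint
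from $S$; and the steps of (Y3) and (Y5) involve $B$.
\end{itemize}
The second formula follows, since $(m-1)+\binom{m-1}2=\binom m2$.
\end{proof}

So $X$ carries $m$ copies of the cohomology of $C$, while $Y$ carries only
one. What $Y$ has in exchange comes from $RAB$ and $SAB$, and these may be
much simpler than their intersection~$C$.

\begin{example}\label{P4}
Let $V=\Pbb^4$ and $m=2$. Take general hyperplanes for $A$, $B$, and
general cubic hypersurfaces for $R$, $S$. Then $SA$, $SB$, $RA$ are cubic
surfaces, $RAB$ and $SAB$ are plane cubics, and $C$ consists of nine
points. The towers $X$ and $Y$ have four and six steps, and
\begin{align*}
H(X)&=1+5w+47w^2+5w^3+w^4\quad,\\
H(Y)&=1+7w+42w^2+7w^3+w^4+2(u+v)(w+w^2)\quad.
\end{align*}
Thus $X\le_K Y$, while $b_4$ drops from $47$ to $42$, and
$\sum_p h^{p,p}$ drops from $59$ to~$58$.
\end{example}

\begin{example}\label{grid}
Let $F$ be any nonsingular projective variety, $V=(\Pbb^1)^4\times F$, and
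$m=2$. Let $A$, $B$ be fibers of the first and second projections to
$\Pbb^1$. Let $R$, $S$ be unions of $d$ fibers of the third and fourth
projections. Then $RAB$ and $SAB$ each consist of $d$ copies of
$\Pbb^1\times F$, and $C$ consists of $d^2$ copies of $F$. Hence
$$H(Y)-H(X)=\left(2d\,w(1+w)^2-d^2w^2\right)H(F)\quad.$$
If $F$ is a point, all centers are disjoint unions of rational surfaces. In
this case $X$ and $Y$ have no odd cohomology, and their topological Euler
characteristics satisfy $\chi(X)-\chi(Y)=d^2-8d$.
\end{example}

\subsection{}
The same phenomenon takes place in every birational class, with any
prescribed ratio.

\begin{theorem}\label{ratiothm}
Let $V_0$ be a nonsingular projective variety of dimension $n\ge 4$, and
let $c>0$. Then there are varieties $X$, $Y$, both obtained from $V_0$ by
blow-ups along nonsingular centers of codimension~$2$, such that
$X\le_K Y$ and
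\begin{itemize}
\item $b_{2j}(X)>c\cdot b_{2j}(Y)$ for $2\le j\le n-2$;
\item $\sum_p h^{p,p}(X)>c\cdot\sum_i b_i(Y)$.
\end{itemize}
\end{theorem}

\begin{proof}
Blowing up successively the base loci of two general pencils of very ample
divisors on $V_0$, we obtain a variety $V$ with a surjective morphism
$$\pi=(\pi_1,\pi_2):V\to\Pbb^1\times\Pbb^1\quad.$$
Let $A$, $B$ be general very ample divisors on $V$. The fibers of $\pi$
have dimension at least~$2$, so $A\cap B$ meets all of them. Let $F$ be a
general fiber of $\pi|_{A\cap B}$; it is nonempty and nonsingular, of
dimension $n-4$.

Let $R$, $S$ be unions of $d$ general fibers of $\pi_1$, $\pi_2$. Apply
generic smoothness to the restrictions of $\pi_1$, $\pi_2$, $\pi$ to $V$,
$A$, $B$, and $A\cap B$. This shows that $A$, $B$, $R$, $S$ form a marking.
It also shows that $SA$, $SB$, $RA$, $RAB$, $SAB$ each consist of $d$
members of a fixed smooth projective family, and that $H(C)=d^2H(F)$. For
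fixed $m$, Proposition~\ref{hodge} gives
$$H(X)=m\,d^2w^2H(F)+O(d)\quad,\qquad H(Y)=d^2w^2H(F)+O(d)$$
as $d\to\infty$. Now $b_{2j-4}(F)>0$ for $2\le j\le n-2$, and
$h^{0,0}(F)\ge 1$. So both inequalities hold if we take $m\ge 2$ larger
than $c\cdot\sum_i b_i(F)$, and then $d$ large. Finally, $X\le_K Y$ by
Proposition~\ref{ineq}.
\end{proof}

\subsection{}\label{HH}
Let $D^b(X)\to D^b(Y)$ be a $\Cbb$-linear, exact, fully faithful functor,
with $X$ and $Y$ nonsingular and projective. It is of Fourier-Mukai type
(\cite{Orl2}), and it identifies the Hochschild homology of $X$ with a
direct summand of that of $Y$ (\cite{Kuz}). In degree zero, the
Hochschild-Kostant-Rosenberg theorem then gives
$$\sum_p h^{p,p}(X)\le\sum_p h^{p,p}(Y)\quad.$$
Hence Theorem~\ref{ratiothm}, with $c=1$, has the following consequence.

\begin{corol}\label{DKcor}
Every birational class of dimension at least four contains nonsingular
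projective varieties $X\le_K Y$ for which there is no $\Cbb$-linear, exact,
fully faithful functor $D^b(X)\to D^b(Y)$.
\end{corol}


\section{The monotone combinations of Hodge numbers}\label{classif}

\subsection{}
Fix the dimension $n$. In view of the symmetries
$h^{p,q}=h^{q,p}=h^{n-p,n-q}$, every real linear combination of Hodge
numbers may be written as
$$\lambda=\sum_{0\le q\le p\le n-q}\lambda_{p,q}\,h^{p,q}\quad.$$
Here the index $q$ is the distance from the boundary of the Hodge diamond.
The following is our main result.

\begin{theorem}\label{mainthm}
Let $k\ge 1$. The following are equivalent:
\begin{itemize}
\item $\lambda(X)\le\lambda(Y)$ for every K-inequality $X\le_K Y$ of depth
at least $k$ between nonsingular projective varieties of dimension $n$;
\item $\lambda_{p,q}=0$ for all $q>k$, and $\lambda_{p,k}\ge 0$ for
all~$p$.
\end{itemize}
\end{theorem}

The case $k=1$ concerns all K-inequalities, and the case $k=2$ concerns
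those which are isomorphisms in codimension one.

\begin{corol}
For K-inequalities of depth at least $k$ in dimension $n$:
\begin{itemize}
\item All Hodge numbers are nondecreasing if and only if $n\le 2k+1$.
\item For $i\le n$, the Betti number $b_i$ is nondecreasing if and only if
$i\le 2k+1$.
\item If $n\ge 2k+2$, there are examples admitting no $\Cbb$-linear, exact,
fully faithful functor $D^b(X)\to D^b(Y)$. In particular, in every
dimension $n\ge 6$ there are such examples with $X$ and $Y$ isomorphic in
codimension one.
\end{itemize}
\end{corol}

\begin{proof}
Apply the theorem to a single $h^{p,q}$, to $b_i$, and to
$\sum_p h^{p,p}$. For the last statement, use \S\ref{HH}.
\end{proof}

\subsection{}
To prove Theorem~\ref{mainthm} we need examples of every depth. They are
supplied by the following lemma, whose proof is deferred to
\S\ref{susppf}.

\begin{lemma}\label{susp}
Let $(X,Y)$ be a $k$-ordered pair of towers over a marked variety~$V$. Then
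there are a marking of $V\times\Pbb^1\times\Pbb^1$, and a $(k+1)$-ordered
pair $(X',Y')$ of towers over it, such that
$$H(Y')-H(X')=w\,\big(H(Y)-H(X)\big)\quad.$$
\end{lemma}

\begin{prop}\label{supply}
Let $q\ge 1$, and let $F$ be a nonsingular projective variety of dimension
$n-2q$.
\begin{itemize}
\item There is a K-inequality $X\le_K Y$ in dimension $n$, of depth at
least~$q$, with
$$H(Y)-H(X)=w^qH(F)\quad.$$
\item If $q\ge 2$, then for every $d\ge 1$ there is a K-inequality
$X\le_K Y$ in dimension~$n$, of depth at least $q-1$, with
$$H(Y)-H(X)=\left(2d\,w^{q-1}(1+w)^2-d^2w^q\right)H(F)\quad.$$
\end{itemize}
\end{prop}

\begin{proof}
For the first statement, mark $\Pbb^2\times F$ by the inverse images of two
lines, one horizontal and one vertical. The empty tower and the blow-up of
the intersection of these two divisors form a $1$-ordered pair, with
difference $wH(F)$. Apply Lemma~\ref{susp} to this pair $q-1$ times.

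For the second statement, apply Lemma~\ref{susp} $q-2$ times to the pair of
Example~\ref{grid}, which is $1$-ordered by Proposition~\ref{ineq}.

In both cases, Lemma~\ref{kordlem} gives the K-inequality and the bound on
its depth.
\end{proof}

\subsection{}
We can now complete the classification.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
The second condition implies the first by Proposition~\ref{positive}.

Conversely, assume the first condition. View $\lambda$ as a linear form on
polynomials in $u$ and $v$, by letting $h^{p,q}$ be the coefficient of
$u^pv^q$. Let $k\le q\le n/2$, and let $F$ be nonsingular and projective of
dimension $n-2q$. The first part of Proposition~\ref{supply} gives
$$\lambda(w^qH(F))\ge 0\quad.$$
If $q>k$, the second part applies as well. Dividing by $d^2$ and letting
$d\to\infty$, it gives the opposite inequality. Hence
$$\lambda(w^qH(F))=0\qquad\text{for $q>k$.}$$

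We now argue by descending induction on $q\ge k$. Assume that
$\lambda_{p,q'}=0$ for all $q'>q$; this is vacuous for the largest value
of~$q$. Then
$$\lambda(w^qH(F))=\sum_{j=0}^{n-2q}\lambda_{q+j,q}\,h^{j,0}(F)\quad.$$
For $F=\Pbb^{n-2q}$ the right-hand side is $\lambda_{q,q}$. For
$1\le j\le n-2q$, let $F$ be the product of $\Pbb^{n-2q-j}$ and a
nonsingular hypersurface in $\Pbb^{j+1}$, of geometric genus~$p_g$. The
right-hand side is then
$$\lambda_{q,q}+p_g\,\lambda_{q+j,q}\quad,$$
and $p_g$ can be made arbitrarily large. It follows that all
$\lambda_{p,q}$ vanish if $q>k$, and that they are nonnegative if $q=k$.
\end{proof}

Only Lemma~\ref{susp} remains to be proved.


\section{Proof of Lemma~\ref{susp}}\label{susppf}

\subsection{}
The plan is to embed $X$ and $Y$ as divisors in two {\em K-equivalent\/}
towers $M_X$, $M_Y$ over $V\times\Pbb^1$. The K-inequality between $X$ and
$Y$ will then become an inequality between the orders of these two
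divisors. One more blow-up will convert it back into a K-inequality.

Mark $V\times\Pbb^1$ by the inverse images of the marked divisors of $V$,
and by one new horizontal divisor
$$G=V\times\{0\}\quad.$$
Fix an integer $N$ larger than the levels of all the vertical divisors of
$X$ and~$Y$.

\subsection{}
The tower $M_X$ over $V\times\Pbb^1$ is built in three stages.
\begin{itemize}
\item[(M1)] Perform the steps of $X$. This produces $X\times\Pbb^1$, with
$G=X\times\{0\}$.
\item[(M2)] For each vertical divisor $D$ present at the end of (M1),
perform the chain of length $N-\ell(D)$ from $D$ along $G$.
\item[(M3)] As long as there is a pair consisting of a vertical divisor of
level less than $N$ and a horizontal divisor which has not yet been used
for a step, perform the corresponding step.
\end{itemize}
The last stage terminates. Indeed, the set of horizontal divisors is fixed,
so each vertical divisor of level $\ell<N$ gives rise to finitely many of
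level $\ell+1$; and those of level $N$ give rise to none.

The tower $M_Y$ is built from $Y$ in the same way, with the same $N$.

\begin{lemma}\label{GisX}
The divisor $G$ of $M_X$ is isomorphic to $X$. Likewise, the divisor $G$ of
$M_Y$ is isomorphic to $Y$.
\end{lemma}

\begin{proof}
The steps of (M2) do not change $G$, by Lemma~\ref{strata}. After (M2),
every vertical divisor of level less than $N$ has been separated from $G$.
By induction, all centers and all exceptional divisors of (M3) are
therefore disjoint from $G$.
\end{proof}

\subsection{}
Choose initial orders on $V\times\Pbb^1$. Let $g$ be the order of $G$, let
$\eta$ be the sum of the other horizontal orders, and let $\rho$ be the sum
of the vertical orders. The functions $\kappa_X$, $\sigma_X$, etc., are
evaluated at the orders of the divisors coming from~$V$.

\begin{lemma}\label{Morders}
With this notation:
\begin{itemize}
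\item $\kappa_{M_X}=\min(\eta+g,\,N\rho)$.
\item The final order of $G$ in $M_X$ is
$\gamma_X:=\max(0,\;g-N\rho+\kappa_X)$.
\item If $\gamma_X>0$, then $\sigma_{M_X}=\sigma_X+\gamma_X$.
\end{itemize}
The same statements hold for $Y$.
\end{lemma}

\begin{proof}
We use the facts listed in \S\ref{orders}. They give
$\kappa_{M_X}\le\eta+g$, with equality if all the final horizontal orders
vanish. They also give $\kappa_{M_X}\le N\rho$, with equality if all the
vertical divisors of level less than $N$ have final order~$0$. Now every
pair consisting of such a vertical divisor and a horizontal divisor has
been used for a step. From that step on, one of the two has order~$0$.
Therefore one of the two equalities holds, and this proves the first
statement.

Let $t(D)$ be the vertical orders at the end of (M1), so that
$$\sum_D(N-\ell(D))\,t(D)=N\rho-\kappa_X\quad.$$
By Lemma~\ref{chain}, stage (M2) consumes $\min(g,\,N\rho-\kappa_X)$. It
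therefore leaves $G$ with order~$\gamma_X$. If $\gamma_X=0$, this order
remains~$0$. If $\gamma_X>0$, then (M1) and (M2) have consumed $N\rho$,
which is the most that $M_X$ can consume; so (M3) changes no order. This
proves the second statement.

The third statement follows as well, because (M2) changes neither the sum
of the vertical orders nor the horizontal orders other than that of $G$.
\end{proof}

In particular $\kappa_{M_X}=\kappa_{M_Y}$. Hence $M_X$ and $M_Y$ are
K-equivalent, by Lemma~\ref{kordlem}, and Proposition~\ref{positive} gives
\begin{equation}\label{MXMY}
H(M_X)=H(M_Y)\quad.
\end{equation}

\subsection{}
Finally, mark $V\times\Pbb^1\times\Pbb^1$ by the inverse images of the
marked divisors of $V\times\Pbb^1$, and by one new vertical divisor
$$T=V\times\Pbb^1\times\{0\}\quad.$$
Let $X'$ be the tower consisting of the steps of $M_X$, followed by the
step with center $T\cap G$. Thus $X'$ is the blow-up of $M_X\times\Pbb^1$
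along $G\times\{0\}$. Define $Y'$ in the same way from $M_Y$.

By Lemma~\ref{GisX},
$$H(X')=(1+w)H(M_X)+w\,H(X)\quad,$$
and similarly for $Y'$. Together with \eqref{MXMY}, this gives the formula
stated in Lemma~\ref{susp}.

\subsection{}
It remains to check that $(X',Y')$ is $(k+1)$-ordered. Let $\tau$ be the
initial order of $T$. By Lemma~\ref{Morders},
$$\kappa_{Y'}-\kappa_{X'}=\min(\tau,\gamma_Y)-\min(\tau,\gamma_X)\quad.$$
This is nonnegative, since $\kappa_X\le\kappa_Y$ implies
$\gamma_X\le\gamma_Y$.

Suppose it is positive. Then $\gamma_Y>\gamma_X\ge 0$, and hence
$\kappa_Y>\kappa_X$. As $(X,Y)$ is $k$-ordered, $\sigma_Y\ge k$. A step
lowers the sum of all the orders by the amount it consumes, so the last
part of Lemma~\ref{Morders} gives
$$\sigma_{Y'}=\sigma_Y+\gamma_Y+\tau-\min(\tau,\gamma_Y)
\ge\sigma_Y+\gamma_Y\ge k+1\quad.$$
This proves Lemma~\ref{susp}, and with it Theorem~\ref{mainthm}.


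\end{document}
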